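\documentclass[12pt, leqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}[section]
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theo]{Remark}
\newtheorem{example}[theo]{Example}
\newtheorem{notation}[theo]{Notation}
\numberwithin{equation}{section}

\newcommand{\rat}{\mathbf Q}
\newcommand{\ent}{\mathbf Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}
\newcommand{\cT}{\mathcal T}
\newcommand{\cY}{\mathcal Y}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\ff}{\mathfrak f}
\newcommand{\fF}{\mathfrak F}
\newcommand{\fn}{\mathfrak n}
\newcommand{\E}{\mathbf E}
\newcommand{\e}{\mathbf e}

\begin{document}

\title[Norm equations with a fixed polynomial]{Norm equations with a fixed polynomial and the Hasse principle for almost all fields}
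\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $k$ be a number field, and fix a separable polynomial $P \in k[t]$ of arbitrary positive degree. We prove the Hasse principle for $N_{K/k}(z) = P(t)$ for $100\%$ of the extensions $K/k$ with a given abelian Galois group, with a power saving when the degree is prime. We also prove it, with a power saving, for the constant twists of a fixed diagonal conic bundle with non-constant coefficients. All results are unconditional.
\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be a number field, $L$ a finite \'etale $k$-algebra, and $P \in k[t]$ a non-constant polynomial. We consider the affine variety $X_L$ given by
$$N_{L/k}(z) = P(t) \neq 0.$$
If $P$ is replaced by a constant, we get a torsor under a torus. Its Hasse principle is controlled by the Brauer group \cite{Sa}, and the obstruction is made explicit in \cite{BLP} and \cite{BL} for algebras having a cyclic factor. A conjecture of Colliot-Th\'el\`ene \cite{CT} predicts that the Brauer group also controls the Hasse principle for smooth compactifications of $X_L$.

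\medskip
The conjecture is known for Ch\^atelet surfaces \cite{CTSSD}, and in several cases where the irreducible factors of $P$ have very small degree (see for instance \cite{DSW}, \cite{BM}, \cite{AW}). For arbitrary $P$ and cyclic $L$ it follows from Schinzel's hypothesis (\cite{CTS}, \cite{CTSD}). Unconditional results in arbitrary degree were obtained over $\rat$ by averaging over the polynomial: see Skorobogatov and Sofos \cite{SS}, Browning, Sofos and Ter\"av\"ainen \cite{BST}, Diao \cite{D}, and, for binomials, Balestrieri and Rome \cite{BR}.

\medskip
In this paper the polynomial is {\it fixed and of arbitrary degree}, and it is the field that varies. Here is the simplest case of our results.

\medskip
\noindent
{\bf Theorem.} {\it Let $P \in \rat[t]$ be non-constant. There exists $\delta > 0$ such that
$$x^2 - dy^2 = P(t) \neq 0$$
satisfies the Hasse principle for all squarefree integers $d$ with $|d| \le D$, with $O(D^{1-\delta})$ exceptions.}

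\medskip
Because of the power saving, the Hasse principle also holds for almost all $d$ in sparse sets, such as the primes. In general we have the following (see Corollaries \ref{abelian} and \ref{multinorm}).

\medskip
\noindent
{\bf Theorem.} {\it Assume that $P \in k[t]$ has a simple root in $\bar k$. Let $A \neq 0$ be a finite abelian group, and let $K'$ be a finite \'etale $k$-algebra, possibly zero. Then $X_{K \times K'}$ satisfies the Hasse principle for $100\%$ of the extensions $K/k$ with group $A$, ordered by conductor. If $A$ has prime order, there are $O(D^{1-\delta})$ exceptions of conductor at most $D$, for some $\delta > 0$.}

\medskip
The method also applies to conic bundles. Frei and Sofos \cite{FS} proved the Hasse principle for $100\%$ of the diagonal conic bundles over $\rat$ when all the coefficients vary. We show that it suffices to vary two scalars, over any number field (see Theorem \ref{conics}).

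\medskip
\noindent
{\bf Theorem.} {\it Let $f_1,f_2,f_3 \in k[t]$ be non-constant, with separable product. Among the $\asymp D^2$ pairs $(a,b)$ of square classes of conductor at most $D$, only $O(D^{2-\delta})$ give a conic bundle
$$a f_1(t) z_1^2 + b f_2(t) z_2^2 = f_3(t) z_3^2$$
that fails the Hasse principle.}

\medskip
These results do not settle the conjecture for any individual field, and they do not give weak approximation.

\medskip
The proofs do not use prime values of polynomials. We look for a small value of $t$ at which $P$ has a bounded number of prime factors. There are then two sets of conditions: the primes dividing $P(t)$ must split in $K$, and $P(t)$ must be a local norm at the primes ramified in $K$. We expand both in characters. The terms determined by the reciprocity law give a positive main term, and the others cancel on average over $K$. Separating the terms in this way is an idea found in Heath-Brown \cite{HB}, Friedlander and Iwaniec \cite{FI2}, and \cite{FS}. The values of $P$ form a very sparse set, and we obtain the cancellation by Linnik's device of raising a character sum to a high power \cite{Li}.

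\medskip
Section \ref{notation} fixes the notation and lists the results we quote. The averaging over characters is done in \S \ref{symbols}. Section \ref{split} contains the main result, Theorem \ref{main}, a statement on locally split values in the spirit of \cite{HW}, Conjecture 9.1. We apply it to norm equations in \S \ref{norm} and to conic bundles in \S \ref{conic section}. In \S \ref{nonabelian}, a softer argument gives a $100\%$ result for some families of non-abelian fields.

\section{Definitions and notation}\label{notation}

{\bf Generalities}

\medskip
Let $\cO$ be the ring of integers of $k$, and set $g = [k:\rat]$. We write $N\mathfrak a$ for the absolute norm of an ideal, and $\e(s) = \exp(2\pi i s)$. By the conductor of an abelian extension we mean the absolute norm of its conductor.

Let $A$ be a finite abelian group of exponent $m > 1$, and set $A^\vee = {\rm Hom}(A,\rat/\ent)$. By class field theory, an element $\chi \in H^1(k,A)$ has local components $\chi_v : k_v^\times \to A$, and $\sum_v \chi_v(z) = 0$ for all $z \in k^\times$. The kernel of $\chi_v$ is the group of local norms from the extension defined by $\chi$.

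\bigskip
{\bf Binary forms}

\begin{notation}\label{data}
Let $P_1,\dots,P_r \in k[t]$ be distinct monic irreducible polynomials, with $r \ge 1$. Set $k_i = k[t]/(P_i)$, and let $\theta_i$ be the class of $t$. For $x = (x_0,x_1)$, set
$$L_i(x) = x_0 - \theta_i x_1, \qquad F_i = N_{k_i/k}(L_i), \qquad F = F_1 \cdots F_r, \qquad n = \deg F.$$
For each $i$ we fix a surjective homomorphism $\varphi_i : A \to A_i$ and an element $a_i \in H^1(k_i,A_i)$. We regard $A_i^\vee$ as a subgroup of $A^\vee$.

For $\chi \in H^1(k,A)$, set $\xi_i = a_i + {\rm res}_{k_i/k}(\varphi_i\chi)$. If $x \in k_v^2$ and $F(x) \neq 0$, set
$$\beta_{i,v}(x) = \sum_{w | v} \xi_{i,w}(L_i(x)) = \sum_{w | v} a_{i,w}(L_i(x)) + \varphi_i\chi_v(F_i(x)).$$
\end{notation}

\begin{notation}\label{S}
Let $S$ consist of the archimedean places and of the places above the primes $p \le p_0$, where $p_0 \ge m$ is large enough in terms of the above data. In particular, we require that $\cO_S$ be principal, that $P_1 \cdots P_r$ lie in $\cO_S[t]$ and have discriminant in $\cO_S^\times$, and that the $a_i$ be unramified outside $S$. One more lower bound for $p_0$ is imposed in the proof of Proposition \ref{sieve}. The letters $\fp,\fq$ always denote primes outside $S$, and $\pi_\fp$ is a generator of $\fp\cO_S$.

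Let $R = R(\chi)$ be the set of primes $\fq$ at which $\chi$ ramifies, and set
$$N(\chi) = \prod_{\fq \in R} N\fq, \qquad I_\fq = \chi_\fq(\cO_\fq^\times).$$
We say that $\chi$ is {\it $Y$-large} if $N(\rho\chi) \ge Y$ for all $i$ and all non-zero $\rho \in A_i^\vee$. If $Y > 1$, this implies that the groups $\varphi_i(I_\fq)$, $\fq \in R$, generate $A_i$.

A {\it cell} is a non-empty subset $U \subset \prod_{v \in S} k_v^2$ obtained by requiring each $L_i(x_v)$ to lie in a given class of $(k_i \otimes k_v)^\times$ modulo $m$-th powers. There are finitely many cells, and they are open. For $v \in S$, the function $\beta_{i,v}$ is constant on $U$; let $\beta_i(U)$ be the sum of these constants.
\end{notation}

Implied constants, as well as the constants $C$ and $\delta$, may depend on these data and on $S$, but never on $\chi$.

\bigskip
{\bf Results from analytic number theory}

\medskip
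We use the following classical results.

\medskip
(A) (Weil; see \cite{LN}, Theorem 5.41.) Let $\psi$ be a character of order $d > 1$ of ${\bf F}_q^\times$. If $f \in {\bf F}_q[t]$ is monic, is not a $d$-th power, and has at most $n$ distinct roots, then $|\sum_t \psi(f(t))| \le (n-1)\sqrt q$.

\medskip
(B) (Landau \cite{La}.) For every number field $k'$ there is $c > 0$ such that $\sum_{N\mathfrak a \le Q} \psi(\mathfrak a) \ll N\mathfrak m \cdot Q^{1-c}$ for all non-principal ray class characters $\psi$ of $k'$ modulo $\mathfrak m$.

\medskip
(C) (Cohen; see \cite{Se}, Theorem 3.4.4.) A thin subset of $k^N$ contains $O(Y^{gN - g/2}\log Y)$ points of $\cO^N$ whose coordinates have all their archimedean absolute values at most $Y$.

\medskip
(D) (Fundamental lemma of the sieve; see \cite{FI1}, Chapter 6.) For every $\kappa \ge 1$ there is $s \ge 1$ with the following property. Let $Z \ge 2$, let $\Pi$ be a product of distinct primes $p < Z$, and let $G$ be a multiplicative function with $0 \le G(p) \le \min(\kappa/p,1/2)$. Then there are real numbers $\lambda_l$, for $l \mid \Pi$ and $l \le Z^s$, such that $|\lambda_l| \le 1$, $\sum_{l | N} \lambda_l \le 0$ for all divisors $N > 1$ of $\Pi$, and $\sum_l \lambda_l G(l) \gg_\kappa (\log Z)^{-\kappa}$.

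\medskip
(E) (\cite{T}, Theorem III.3.5.) If $f \ge 0$ is multiplicative and at most $B$ on prime powers, then $\sum_{N \le D} f(N) \ll_B \frac{D}{\log D} \sum_{N \le D} f(N)/N$.

\section{Characters and power residue symbols}\label{symbols}

Fix an embedding of $\bar k$ in $\bf C$. Let $d > 1$ be a divisor of $m$. If $N\fq \equiv 1 \pmod d$, we choose once and for all a prime $\mathfrak Q$ of $k(\mu_d)$ above $\fq$; note that $N\mathfrak Q = N\fq$. For $z \in \cO_S$, let $[z/\fq]_d$ be the $d$-th power residue symbol $(z/\mathfrak Q)_d$, which is $0$ if $\fq$ divides $z$. For a squarefree product $\ff$ of such primes, we define $[z/\ff]_d$ by multiplicativity.

If $c \in A$ has order $d$ and $\rho \in A^\vee$, let $\langle \rho,c \rangle$ be the integer between $0$ and $d-1$ such that $\rho(c) = \langle \rho,c \rangle/d$. Let $\fq \in R(\chi)$. The ramification at $\fq$ is tame, so $I_\fq$ is cyclic, of order $d_\fq$ dividing $N\fq - 1$. It has a unique generator $c_\fq$ such that
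\begin{equation}\label{tame}
\e(\rho\chi_\fq(z)) = [z/\fq]_{d_\fq}^{\langle \rho,c_\fq \rangle}
\end{equation}
for all $\rho \in A^\vee$ and all $z \in \cO_S$ prime to $\fq$. Since $\cO_S$ is principal, $\chi$ is determined by $R$, the $c_\fq$, and $\chi_S = (\chi_v)_{v \in S}$. There are finitely many possibilities for $\chi_S$.

\begin{notation}\label{types}
A {\it type} is a pair $\tau = (c,\mu)$, where $c \in A$ has order $d(\tau) > 1$ and $\mu \in \{0,\dots,d(\tau)-1\}^r$. Let $\cT$ be the finite set of types.

A {\it marking} of $\chi$ is a family $\nu = (\nu_\fq)_{\fq \in R}$ with $\nu_\fq \in \{0,\dots,d_\fq-1\}^r$. Given a marking, let $\ff_\tau$ be the product of the $\fq \in R$ such that $(c_\fq,\nu_\fq) = \tau$.
\end{notation}

The pair $(\chi,\nu)$ is determined by $\chi_S$ and the ideals $\ff_\tau$, and $\prod_\tau N\ff_\tau = N(\chi)$. As $\chi$ has at least $2^{|R(\chi)|}$ markings, we get
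\begin{equation}\label{count}
\sum_{N(\chi) \le D} 2^{|R(\chi)|} \ll D(\log D)^{|\cT|} \qquad (D \ge 2).
\end{equation}

For a non-zero $z \in \cO_S$, let $\|z\|$ be the product of the norms of the primes $\fp$ dividing $z$. We say that $z$ and $z'$ are {\it $d$-equivalent} if $v_\fp(z) \equiv v_\fp(z') \pmod d$ for all $\fp \notin S$. Set $B = \max(2|\cT|, gn+1)$.

\begin{prop}\label{average}
There are an integer $J \ge 1$ and a constant $C$ with the following property. Let $D, Y \ge 2$, let $Y^{-1} \le \omega \le 1$, let $\tau$ be a type, and set $d = d(\tau)$. Let $(z_y)_{y \in \cY}$ be a family of at most $H$ non-zero elements of $\cO_S$ with $\|z_y\| \le Y^B$. Assume that $z_y$ and $z_{y'}$ are $d$-equivalent for at most $\omega^2H^2$ pairs $(y,y')$. Let $w_y$ be complex numbers with $|w_y| \le 1$, depending on $(\chi,\nu)$ only through $\chi_S$ and the $\ff_\sigma$ with $\sigma \neq \tau$. Then
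$$\sum_{\substack{(\chi,\nu) \\ N(\chi) \le D, \ N\ff_\tau \ge Y^{1/B}}} \Big| \sum_{y \in \cY} w_y [z_y/\ff_\tau]_d \Big| \ll \omega^{1/2J} H D(\log D)^C.$$
\end{prop}

\noindent
{\bf Proof.} Fix $\chi_S$ and the $\ff_\sigma$ for $\sigma \ne \tau$, and set $Q = D/\prod_{\sigma \neq \tau} N\ff_\sigma$. We may assume that $Q \ge Y^{1/B}$. The sum of $Q$ over all these choices is $O(D(\log D)^{|\cT|})$. Hence it suffices to show that
\begin{equation}\label{bilinear}
\sum_{y \in \cY} \Big| \sum_{N\ff \le Q} b_\ff [z_y/\ff]_d \Big| \ll \omega^{1/2J} H Q (\log 2Q)^J
\end{equation}
for all complex numbers $b_\ff$ with $|b_\ff| \le 1$.

At most $\omega H$ indices $y$ belong to an equivalence class containing more than $\omega H$ indices. They contribute $O(\omega HQ)$, and we remove them.

Set $k' = k(\mu_d)$. The $J$-th power of the inner sum in (\ref{bilinear}) is
$$\Sigma_y = \sum_{N\fF \le Q^J} b'_\fF \, (z_y/\fF)_d,$$
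where $\fF$ runs over the ideals of $k'$ prime to $S$, and $|b'_\fF|$ is at most the number of ways of writing $\fF$ as an ordered product of $J$ ideals. Thus $\sum |b'_\fF|^2 \ll Q^J(\log 2Q)^{J^2}$. Consider the Gram matrix
$$\Gamma_{y,y'} = \sum_{N\fF \le Q^J} (z_y/\fF)_d \overline{(z_{y'}/\fF)_d} = \sum_{N\fF \le Q^J} (z_y z_{y'}^{d-1}/\fF)_d.$$
Its entries are $O(Q^J)$. Suppose that $z_y$ and $z_{y'}$ are not $d$-equivalent. Then $z_yz_{y'}^{d-1}$ is not a $d$-th power in $k'$, since $k'/k$ is unramified outside $S$. By Artin reciprocity, the last summand is a non-principal ray class character. For its modulus we can take a fixed modulus supported on $S$ times the primes outside $S$ dividing $z_yz_{y'}$; this has norm $O(Y^{2Bm})$. By (B),
$$\Gamma_{y,y'} \ll Y^{2Bm} Q^{J(1-c)} \le \omega Q^J,$$
provided that $Jc/B \ge 2Bm+1$. We fix $J$ so that this holds for all $d$.

The row sums of $(|\Gamma_{y,y'}|)$ are therefore $O(\omega HQ^J)$, and so is the largest eigenvalue of $\Gamma$. Hence
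$$\sum_y |\Sigma_y|^2 \ll \omega H Q^{2J} (\log 2Q)^{J^2}.$$
By H\"older's inequality, the left side of (\ref{bilinear}) is at most $H^{1-1/2J} (\sum_y |\Sigma_y|^2)^{1/2J}$, and (\ref{bilinear}) follows. \qed

\section{Binary forms - locally split values}\label{split}

We use Notations \ref{data}, \ref{S} and \ref{types}. This section is devoted to the following theorem.

\begin{theo}\label{main}
There exist $\delta > 0$ and $C$ such that, for all $D, Y \ge 2$, the following holds for all $Y$-large $\chi \in H^1(k,A)$ with $N(\chi) \le D$, with
$$O(D(\log D)^C Y^{-\delta})$$
exceptions. Let $U$ be a cell, and let $b_{i,\fq} \in \varphi_i(I_\fq)$, for $1 \le i \le r$ and $\fq \in R$, be such that
\begin{equation}\label{star}
\beta_i(U) + \sum_{\fq \in R} b_{i,\fq} = 0 \qquad \text{for all } i.
\end{equation}
Then there exists $x \in k^2 \cap U$ such that, for all $i$, we have $\beta_{i,\fq}(x) = b_{i,\fq}$ if $\fq \in R$, and $\beta_{i,v}(x) = 0$ if $v \notin S \cup R$.
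\end{theo}

Condition (\ref{star}) is necessary, by the reciprocity law for $\xi_i$.

Since there are finitely many cells, we may fix $U$. By (\ref{count}), we may assume that $Y$ is large. The proof is given at the end of the section, after some preparation.

\bigskip
{\bf Integral points in a cell}

\medskip
By weak approximation $U$ contains a point $x^* \in k^2$. Multiplying by the $m$-th power of an integer, we may assume that $x^* \in \cO^2$. We use coordinates with respect to a $\ent$-basis of $\cO$ containing $1$. Choose a positive integer $M$ composed of primes $p \le p_0$, and a small box $\Omega \subset \cO^2 \otimes {\bf R}$ around $x^*$, such that
$$\cB = \{ x \in \cO^2 \ | \ x \equiv x^* \ ({\rm mod} \ M), \ x \in Y\Omega \}$$
is contained in $U$ for all $Y$. We have $|\cB| \asymp Y^{2g}$, and $\|F(x)\| \le Y^B$ for $x \in \cB$.

Let $h$ be a function on $(\cO/N\cO)^2$, where the integer $N$ has no prime factor $p \le p_0$. We denote its mean value by $\E h$. If $|h| \le 1$, then cutting the box into cubes of side $MN$ gives
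\begin{equation}\label{periodic}
\frac{1}{|\cB|} \sum_{x \in \cB} h(x) = \E h + O(N/Y).
\end{equation}

For a vector $\mu$, set $F^\mu = \prod_i F_i^{\mu_i}$. Let $\mu \in \{0,\dots,d-1\}^r$ be non-zero. Applying (A) to each line on which $x_1$ is a non-zero constant, we get
\begin{equation}\label{weil}
| \E [F^\mu/\fq]_d | \le n (N\fq)^{-1/2}.
\end{equation}

\begin{notation}\label{rough}
Set $\kappa = 2gnm^{gr}$. Let $s$ be as in (D), let $J$ be as in Proposition \ref{average}, and set
$$Z = Y^\eta, \qquad \eta = \frac{1}{24Js(g+1)}.$$
For a prime number $p > p_0$, set $h_p(x) = 1$ if some prime above $p$ divides $F(x)$, and $h_p(x) = 0$ otherwise. Let $\Pi$ be the product of the primes $p_0 < p < Z$, and for $l \mid \Pi$ set $h_l = \prod_{p|l} h_p$. We say that $x \in \cB$ is {\it rough} if $h_p(x) = 0$ for all $p \mid \Pi$. In this case $F(x)$ has at most $B/\eta$ prime factors outside $S$.

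Let $\cG$ be the set of rough $x$ that are non-zero modulo every $\fp \notin S$, and such that for each $i$ the greatest common divisor of $m$ and all the $v_\fp(F_i(x))$, $\fp \notin S$, is $1$.
\end{notation}

\begin{lemma}\label{few}
{\rm (1)} If $\fp$ lies above a prime $p \ge Z$, then $\fp$ divides $F(x)$ for $O(|\cB|/Z)$ points $x \in \cB$.

{\rm (2)} The number of rough points not in $\cG$ is $O(|\cB|/Z)$.
\end{lemma}

\noindent
{\bf Proof.} (1) The set $\cB$ is a disjoint union of progressions $(x_0 + jM,x_1)$, where $j$ runs over $\asymp Y$ consecutive integers. Since $F$ is monic in $x_0$, the condition holds for at most $n$ classes of $j$ modulo $p$. The proportion is thus $O(1/p + 1/Y)$.

(2) At most $O(|\cB|/(N\fp)^2)$ points of $\cB$ are zero modulo $\fp$. If such a point is rough, then $N\fp \ge Z$, and the sum over these $\fp$ is $O(|\cB|/Z)$. If the condition on valuations fails, then $F_i(x) \in \cO_S^\times k^{\times \ell}$ for some $i$ and some prime $\ell \mid m$. As $\cO_S^\times$ is finitely generated, this defines a thin set, and we apply (C). \qed

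\bigskip
{\bf The conditions at the ramified primes}

\medskip
For $\fq \in R$ and $1 \le i \le r$, let $u_{i,\fq} \in \cO_S$ be prime to $\fq$. Set
$$W_\fq(x) = \prod_{i=1}^r \ \sum_{j=0}^{d_\fq-1} [u_{i,\fq}/\fq]_{d_\fq}^{-j} \, [F_i(x)^j/\fq]_{d_\fq}, \qquad W = \prod_{\fq \in R} W_\fq.$$
The $i$-th factor of $W_\fq(x)$ is $1$ if $\fq$ divides $F_i(x)$. Otherwise it is $d_\fq$ if $\chi_\fq(F_i(x)) = \chi_\fq(u_{i,\fq})$, and $0$ if not. In particular $0 \le W \le m^{r|R|}$. Expanding the product, we get a sum over the markings of $\chi$:
\begin{equation}\label{expand}
W = \sum_\nu \epsilon_\nu \Phi_\nu, \qquad \Phi_\nu(x) = \prod_{\fq \in R} [F^{\nu_\fq}(x)/\fq]_{d_\fq}, \qquad |\epsilon_\nu| = 1.
\end{equation}
Only the $\epsilon_\nu$ depend on the $u_{i,\fq}$. Let $\fn(\nu)$ be the product of the $\fq$ with $\nu_\fq \neq 0$, and set
$$E_1(\chi) = \frac{1}{|\cB|} \sum_{l | \Pi, \ l \le Z^s} \ \sum_{N\fn(\nu) > Y^{1/2}} \Big| \sum_{x \in \cB} h_l(x)\Phi_\nu(x) \Big|.$$

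\begin{prop}\label{sieve}
There is $c_0 > 0$ such that, for all $\chi$ and all $u_{i,\fq}$,
$$\frac{1}{|\cB|} \sum_{x \ {\rm rough}} W(x) \ \ge \ \frac{c_0}{2^{|R|}(\log Y)^{\kappa}} - E_1(\chi) - O\Big( \frac{(nm^r)^{|R|}}{Z} \Big).$$
Moreover, $\sum_{N(\chi) \le D} E_1(\chi) \ll D(\log D)^C/Z$.
\end{prop}

\noindent
{\bf Proof.} For $p > p_0$, let $W_p$ be the product of the $W_\fq$ with $\fq \mid p$. It has at most $g$ factors, so $W_p \le m^{gr}$. By (\ref{weil}) and the Chinese remainder theorem we have $\E W_p = 1 + O(p^{-1/2})$, with a constant depending only on $g,m,n$. We take $p_0 \ge 2\kappa$ so large that $\E W_p \ge 1/2$. Then $\E W \ge 2^{-|R|}$.

Set $G(p) = \E(h_pW_p)/\E W_p$. Since $\E h_p \le gn/p$, we have $G(p) \le \kappa/p \le 1/2$. Extending $G$ multiplicatively, we get $\E(h_lW) = G(l)\E W$.

Let $l \mid \Pi$. If $N\fn(\nu) \le Y^{1/2}$, then by (\ref{periodic}) the average of $h_l\Phi_\nu$ over $\cB$ is $\E(h_l\Phi_\nu) + O(lY^{-1/2})$. If $N\fn(\nu) > Y^{1/2}$, we apply (\ref{weil}) to the primes of $\fn(\nu)$ not dividing $l$, and get $|\E(h_l\Phi_\nu)| \le n^{|R|} l^{g/2} Y^{-1/4}$. There are at most $m^{r|R|}$ markings. With the weights $\lambda_l$ of (D), we obtain
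\begin{align*}
\frac{1}{|\cB|} \sum_{x \ {\rm rough}} W(x) &\ge \sum_l \frac{\lambda_l}{|\cB|} \sum_{x \in \cB} h_l(x)W(x) \\
&\ge \E W \sum_l \lambda_l G(l) - E_1(\chi) - O\big( (nm^r)^{|R|} Z^{s(g+1)} Y^{-1/4} \big).
\end{align*}
As $Z^{s(g+1)}Y^{-1/4} \le 1/Z$, the first assertion follows.

If $N\fn(\nu) > Y^{1/2}$, there is a type $\tau = (c,\mu)$ with $\mu \neq 0$ and $N\ff_\tau \ge Y^{1/B}$. For each such type and each $l$, we apply Proposition \ref{average} with $\cY = \cB$ and $z_x = F^\mu(x)$. The weight $w_x$ is the product of $h_l(x)$ and of the factors of $\Phi_\nu(x)$ of type other than $\tau$.

Set $d = d(\tau)$. If $z_x$ and $z_{x'}$ are $d$-equivalent, then $F^\mu(x)/F^\mu(x') \in \cO_S^\times k^{\times d}$. This rational function is not a $d$-th power over $\bar k$, so these pairs $(x,x')$ lie in a thin subset of $k^4$. By (C) we can take $H = |\cB|$ and $\omega = Y^{-1/6}$. Hence
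$$\sum_{N(\chi) \le D} E_1(\chi) \ll Z^s Y^{-1/12J} D(\log D)^C \le D(\log D)^C/Z. \eqno\qed$$

\bigskip
{\bf The conditions at the primes dividing $F(x)$}

\medskip
Let $x \in \cG$, and let $\Pi_i(x)$ be the set of primes $\fp$ dividing $F_i(x)$. If $\fp \in \Pi_i(x)$, then $x_1$ is a unit at $\fp$, and $x_0/x_1$ reduces to a simple root of $P_1 \cdots P_r$. Hence the sets $\Pi_i(x)$ are disjoint. Moreover, $L_i(x)$ is a unit at all the places of $k_i$ above $\fp$ but one. This place $w$ has degree one, and $w(L_i(x))$ is equal to $n_\fp = v_\fp(F_i(x))$. If $\fp \notin R$, we get
\begin{equation}\label{sigma}
\beta_{i,\fp}(x) = n_\fp \sigma_\fp, \qquad \text{where} \quad \sigma_\fp = a_{i,w}(\pi_\fp) + \varphi_i\chi_\fp(\pi_\fp) \in A_i.
\end{equation}
If $\fp \notin \Pi_i(x)$, then $\beta_{i,\fp}(x) = \varphi_i\chi_\fp(F_i(x))$, and this is $0$ unless $\fp \in R$.

\begin{notation}
For $x \in \cG$, consider the group
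$$V_x = \prod_{i=1}^r \ \prod_{\fp \in \Pi_i(x)} A_i^\vee,$$
whose order is $O(1)$. Let $V_x^0$ be the subgroup of the $\psi = (\psi_\fp)$ for which there are $\rho_i \in A_i^\vee$ with $\psi_\fp = n_\fp\rho_i$ for all $\fp \in \Pi_i(x)$.
\end{notation}

Suppose that no prime of $R$ divides $F(x)$. The reciprocity law gives $-\chi_\fp(\pi_\fp) = \sum_{v \in S \cup R} \chi_v(\pi_\fp)$. By (\ref{tame}), for all $\psi \in V_x$ we have
\begin{equation}\label{Psi}
\e\Big( -\sum_\fp \psi_\fp(\sigma_\fp) \Big) = \zeta(x,\psi) \prod_{\fq \in R} \Big[ \prod_\fp \pi_\fp^{\langle \psi_\fp,c_\fq \rangle} \Big/ \fq \Big]_{d_\fq},
\end{equation}
where
$$\zeta(x,\psi) = \e\Big( \sum_\fp \psi_\fp\Big( \sum_{v \in S} \varphi_i\chi_v(\pi_\fp) - a_{i,w}(\pi_\fp) \Big) \Big).$$
Note that $\zeta(x,\psi)$ depends on $\chi$ only through $\chi_S$. The right side of (\ref{Psi}) makes sense for all $x \in \cG$; we denote it by $\Psi(x,\psi)$. Set
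$$E_2(\chi) = \frac{1}{|\cB|} \sum_\nu \Big| \sum_{x \in \cG} \ \sum_{\psi \in V_x \setminus V_x^0} \Phi_\nu(x) \Psi(x,\psi) \Big|.$$

\begin{prop}\label{oscillation}
The sum of $E_2(\chi)$ over the $Y$-large $\chi$ with $N(\chi) \le D$ is $O(D(\log D)^C Z^{-1/4J})$.
\end{prop}

\noindent
{\bf Proof.} For a type $\tau = (c,\mu)$, set
$$z_\tau(x,\psi) = F^\mu(x) \prod_\fp \pi_\fp^{\langle \psi_\fp,c \rangle}.$$
This element does not depend on $(\chi,\nu)$, its prime factors divide $F(x)$, and
$$\Phi_\nu(x)\Psi(x,\psi) = \zeta(x,\psi) \prod_{\tau \in \cT} [z_\tau(x,\psi)/\ff_\tau]_{d(\tau)}.$$
Let $\cT^*$ be the set of types with $N\ff_\tau \ge Y^{1/B}$. Since $\chi$ is $Y$-large, for every non-zero $\rho \in A_i^\vee$ there is $(c,\mu) \in \cT^*$ with $\rho(c) \neq 0$.

We claim that if $\psi \notin V_x^0$, then there are $\tau \in \cT^*$ and $\fp$ such that
\begin{equation}\label{nontrivial}
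v_\fp(z_\tau(x,\psi)) \not\equiv 0 \pmod{d(\tau)}.
\end{equation}
Suppose not. Then $\psi_\fp(c) = -n_\fp\mu_i/d(\tau)$ for all $\tau = (c,\mu) \in \cT^*$, all $i$ and all $\fp \in \Pi_i(x)$. As $x \in \cG$, there are integers $j_\fp$ with $\sum_{\fp \in \Pi_i(x)} j_\fp n_\fp \equiv 1 \pmod m$. Set $\rho_i = \sum_{\fp \in \Pi_i(x)} j_\fp\psi_\fp$. Then $\rho_i(c) = -\mu_i/d(\tau)$. Thus the element $\psi_\fp - n_\fp\rho_i$ of $A_i^\vee$ vanishes at $c$ for all $(c,\mu) \in \cT^*$, and is therefore zero. Hence $\psi \in V_x^0$, which proves the claim.

Fix an ordering of $\cT$. For a subset $\cT^* \subset \cT$ and $\tau \in \cT^*$, let $\cY(\cT^*,\tau)$ be the set of pairs $(x,\psi)$, with $x \in \cG$ and $\psi \notin V_x^0$, such that $\tau$ is the first element of $\cT^*$ satisfying (\ref{nontrivial}) for some $\fp$. There are $O(1)$ such sets, and they do not depend on $(\chi,\nu)$. By the claim, the double sum in $E_2(\chi)$ splits into sums over some of these sets, with $N\ff_\tau \ge Y^{1/B}$ in each.

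We apply Proposition \ref{average} to the family $z_\tau(x,\psi)$ indexed by $\cY(\cT^*,\tau)$. Given $(x,\psi)$, choose $\fp$ as in (\ref{nontrivial}). It lies above a prime $p \ge Z$, because $x$ is rough. If $z_\tau(x',\psi')$ is $d(\tau)$-equivalent to $z_\tau(x,\psi)$, then $\fp$ divides $F(x')$. By Lemma \ref{few} (1), there are $O(|\cB|^2/Z)$ equivalent pairs. We can therefore take $H = O(|\cB|)$ and $\omega = Z^{-1/2}$, and the result follows. \qed

\bigskip
\noindent
{\bf Proof of Theorem \ref{main}.} Call a $Y$-large character $\chi$ exceptional if
$$E_1(\chi) + E_2(\chi) > Z^{-1/8J} \qquad \text{or} \qquad (4nm^r)^{|R|} > Z^{1/16J}.$$
By Propositions \ref{sieve} and \ref{oscillation}, and by (\ref{count}), there are $O(D(\log D)^CY^{-\delta})$ exceptional characters with $N(\chi) \le D$, for some $\delta > 0$.

Let $\chi$ be $Y$-large and not exceptional, and let the $b_{i,\fq}$ satisfy (\ref{star}). Choose the $u_{i,\fq}$ such that $\varphi_i\chi_\fq(u_{i,\fq}) = b_{i,\fq}$. Assume that no $x$ has the required properties.

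Let $x \in \cG$ be such that $W(x) > 0$ and no prime of $R$ divides $F(x)$. Then $\beta_{i,\fq}(x) = b_{i,\fq}$ for all $\fq \in R$. The reciprocity law for $\xi_i$ reads $\sum_v \beta_{i,v}(x) = 0$. Together with (\ref{star}) and (\ref{sigma}), it gives
$$\sum_{\fp \in \Pi_i(x)} n_\fp\sigma_\fp = 0 \qquad \text{for all } i.$$
Hence $\Psi(x,\psi) = 1$ for all $\psi \in V_x^0$, by (\ref{Psi}). On the other hand, by our assumption some $\sigma_\fp$ is non-zero, so that $\sum_{\psi \in V_x} \Psi(x,\psi) = 0$. Therefore
$$W(x) \le |V_x^0| \, W(x) = - W(x) \sum_{\psi \in V_x \setminus V_x^0} \Psi(x,\psi).$$

By Lemma \ref{few}, the number of rough $x$ such that $x \notin \cG$, or such that some prime of $R$ divides $F(x)$, is $O(2^{|R|}|\cB|/Z)$. Summing over $x$ and using (\ref{expand}), we get
$$\frac{1}{|\cB|} \sum_{x \ {\rm rough}} W(x) \le E_2(\chi) + O\Big( \frac{(2m^r)^{|R|}}{Z} \Big).$$
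Comparing with Proposition \ref{sieve}, we find
$$(\log Y)^{-\kappa} \ll 2^{|R|} (E_1(\chi) + E_2(\chi)) + \frac{(4nm^r)^{|R|}}{Z} \ll Y^{-\eta/16J}.$$
This is impossible for large $Y$. \qed

\section{Norm equations and abelian extensions}\label{norm}

Let $P \in k[t]$ be non-constant. Choose $t_0 \in k$ with $c = P(t_0) \neq 0$, and set $t = t_0 + x_1/x_0$. Then
\begin{equation}\label{factor}
P(t) = c \prod_{i=1}^r F_i(x)^{e_i},
\end{equation}
where the $F_i$ are as in Notation \ref{data} and the $e_i$ are non-zero integers. One of the $F_i$ is $x_0$, and the other exponents are the multiplicities of the roots of $P$. We have $F(x) \neq 0$ if and only if $t$ is finite and $P(t) \neq 0$.

We take $A_i = e_iA$, let $\varphi_i$ be multiplication by $e_i$, and set $a_i = 0$. We choose $S$ such that moreover $c \in \cO_S^\times$. Then
\begin{equation}\label{local norm}
\chi_v(P(t)) = \chi_v(c) + \sum_i \beta_{i,v}(x).
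\end{equation}

\begin{theo}\label{norm theorem}
Assume that $P$ has a root of multiplicity prime to $m$. There exist $\delta > 0$ and $C$ such that the following holds for all $Y$-large $\chi$ with $N(\chi) \le D$, with $O(D(\log D)^CY^{-\delta})$ exceptions. Let $K/k$ be the extension defined by $\chi$. If $X_K(k_v) \neq \varnothing$ for all $v \in S$, then there is $t \in k$ such that $P(t)$ is non-zero and is a local norm from $K$ at every place.
\end{theo}

\noindent
{\bf Proof.} We may assume that $e_1$ is prime to $m$. Let $\chi$ be such that the conclusion of Theorem \ref{main} holds. The local points determine a cell $U$ on which (\ref{local norm}) vanishes for all $v \in S$.

The groups $\varphi_i(I_\fq)$ generate $A_i$, so for $i \ge 2$ we can choose $b_{i,\fq} \in \varphi_i(I_\fq)$ satisfying (\ref{star}). Set
$$b_{1,\fq} = -\chi_\fq(c) - \sum_{i \ge 2} b_{i,\fq}.$$
This lies in $I_\fq = \varphi_1(I_\fq)$. We have
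$$\sum_{i=1}^r \Big( \beta_i(U) + \sum_{\fq \in R} b_{i,\fq} \Big) = - \sum_{v \in S \cup R} \chi_v(c) = 0,$$
so (\ref{star}) also holds for $i = 1$. If $x$ is given by Theorem \ref{main}, then (\ref{local norm}) vanishes for all $v$. \qed

\medskip
An {\it $A$-extension} of $k$ is a surjective $\chi \in H^1(k,A)$; we also use this name for the corresponding field. Set
$$\varpi = \sum_{a \in A \setminus \{0\}} \frac{1}{[k(\mu_{{\rm ord}(a)}):k]}.$$
By a theorem of Wood (\cite{W}, Theorem 3.1), the number of $A$-extensions of conductor at most $D$ is $\asymp D(\log D)^{\varpi-1}$. By a theorem of Frei, Loughran and Newton (\cite{FLN}, Corollary 1.10), $100\%$ of them satisfy the Hasse norm principle.

\begin{coro}\label{abelian}
{\rm (1)} If $P$ has a root of multiplicity prime to $m$, then $X_K$ satisfies the Hasse principle for $100\%$ of the $A$-extensions $K$, ordered by conductor.

{\rm (2)} If $A$ has prime order, then for every non-constant $P$ there is $\delta > 0$ such that $X_K$ fails the Hasse principle for only $O(D^{1-\delta})$ $A$-extensions of conductor at most $D$.
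\end{coro}

\noindent
{\bf Proof.} Note that $N(\chi)$ is at most the conductor of $\chi$.

(1) Take $Y = (\log D)^{(C+1)/\delta}$ in Theorem \ref{norm theorem}. There are then $O(D/\log D)$ exceptions, which is negligible since $\varpi > 0$. In view of the result on the Hasse norm principle, it remains to show that $100\%$ of the $A$-extensions are $Y$-large.

Let $\rho \in A^\vee$ be non-zero. If $N(\rho\chi) < Y$, then $\rho(c_\fq) = 0$ whenever $N\fq \ge Y$. Let $f_\fq$ be the number of non-zero $a \in A$ of order dividing $N\fq-1$, subject to $\rho(a) = 0$ if $N\fq \ge Y$. Let $f(N)$ be the sum of $\prod_{\fq | \ff} f_\fq$ over the squarefree ideals $\ff$ of norm $N$ prime to $S$. This function is multiplicative and $O(1)$ on prime powers. By (E), the number of $\chi$ with $N(\chi) \le D$ and $N(\rho\chi) < Y$ is
$$\ll \sum_{N \le D} f(N) \ll \frac{D}{\log D} \exp\Big( \sum_{N\fq \le D} \frac{f_\fq}{N\fq} \Big).$$
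The sum of $1/N\fq$ over the primes with $N\fq \le y$ and $N\fq \equiv 1 \pmod d$ is $(\log\log y)/[k(\mu_d):k] + O(1)$. As $\rho(a) \neq 0$ for at least one $a$, the bound is
$$\ll D(\log D)^{\varpi-1} \Big( \frac{\log Y}{\log D} \Big)^{1/m} = o\big( D(\log D)^{\varpi-1} \big).$$

(2) The Hasse norm principle holds for cyclic extensions. If all the multiplicities are divisible by $m$, then $P$ is a constant times an $m$-th power, and there are no exceptions. Otherwise we take $Y = D^{1/2}$ in Theorem \ref{norm theorem}. If $\chi$ is not $Y$-large, then $N(\chi) < Y$, and by (\ref{count}) there are $O(D^{2/3})$ such characters. \qed

\begin{remark}
A positive proportion of the $A$-extensions split completely at all places of $S$ (\cite{FLN}, Theorem 3.1). Hence, under the hypothesis of (1), we have $X_K(k) \neq \varnothing$ for a positive proportion of $K$.
\end{remark}

We now turn to algebras $L = K \times K'$ with $K'$ fixed.

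\begin{coro}\label{multinorm}
Assume that $P$ has a simple root, and let $K'$ be a finite \'etale $k$-algebra. Then both assertions of Corollary \ref{abelian} hold with $X_K$ replaced by $X_{K \times K'}$.
\end{coro}

\noindent
{\bf Proof.} For $w \in K'$, set
$$P_w(t) = P(t) \, N_{K'/k}(1 + P(t)w)^{m-1}.$$
A solution of $N_{K/k}(z) = P_w(t) \neq 0$ gives the point $(t,z,(1+P(t)w)^{1-m})$ of $X_{K \times K'}$. A simple root of $P$ is a simple root of $P_w$, so Corollary \ref{abelian} applies to each $P_w$. Hence it suffices to find a finite set of elements $w$, independent of $K$, with the following property: if $X_{K \times K'}$ is everywhere locally soluble, then so is $N_{K/k}(z) = P_w(t) \neq 0$ for one of them. Recall that $m$-th powers are local norms from $K$.

The degree of $P_w$ is bounded independently of $w$. By (A) and Hensel's lemma, there is a finite set $\Sigma$ of places, containing the archimedean ones, with the following property. If $v \notin \Sigma$ and $w$ is integral at $v$, then the reduction of $P_w$ has a simple root, and $P_w$ takes a value in $k_v^{\times m}$. Choose $v_0 \notin \Sigma$ such that $P$ has a simple root in $k_{v_0}$. Then every $P_w$ takes a value in $k_{v_0}^{\times m}$.

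Consider the classes in the finite group $\prod_{v \in \Sigma} k_v^\times/k_v^{\times m}$ of the form $(P(t_v)/N_{K'/k}(y_v))_v$, with $t_v \in k_v$ and $y_v \in (K' \otimes k_v)^\times$. For each of them choose such $t_v$ and $y_v$. By strong approximation, choose $w$ integral outside $\Sigma \cup \{v_0\}$ such that $1 + P(t_v)w$ is close to $y_v$ for all $v \in \Sigma$. Then $(P_w(t_v))_v$ lies in the given class. If $X_{K \times K'}$ is everywhere locally soluble, then one of these classes consists of local norms from $K$, and the corresponding $w$ has the required property. \qed

\section{Non-abelian extensions}\label{nonabelian}

In a general extension of degree $m \ge 3$, most ramified primes impose no condition on a unit. For such extensions the sieve alone is enough. Consider an ordered family of extensions $K/k$ of degree $m$ with the following properties.

\medskip
(a) For almost all places $v$, the fields in which $v$ splits completely have density at least $1/(2 \cdot m!)$, and any finite number of these conditions are independent.

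(b) The upper density of the $K$ such that $K \otimes k_v$ has no unramified factor for some finite $v \notin S$ tends to $0$ as $S$ increases.

(c) The Hasse norm principle holds for $100\%$ of the $K$.

\begin{prop}\label{symmetric}
For every non-constant $P \in k[t]$, the variety $X_K$ satisfies the Hasse principle for $100\%$ of the fields of such a family.
\end{prop}

\noindent
{\bf Proof.} We use (\ref{factor}), with $A = \ent/m\ent$. Given $\varepsilon > 0$, take $S$ so large that (a) holds outside $S$ and the upper density in (b) is less than $\varepsilon$. For the remaining fields, units are local norms at all $v \notin S$.

Let $U$ be a cell. By Proposition \ref{sieve} with $\chi = 0$, there is a rough point for every large $Y$. Taking a rapidly increasing sequence of values of $Y$, we get points $x^{(1)}, x^{(2)}, \dots$ of $k^2 \cap U$ such that the sets $T_j$ of prime factors of $F(x^{(j)})$ outside $S$ are disjoint and of bounded cardinality. By (a), for $100\%$ of the $K$ there is an index $j$ such that all the primes of $T_j$ split completely in $K$. As there are finitely many cells, this holds for all cells at once.

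If $X_K$ is everywhere locally soluble, then, since $m$-th powers are norms, there is a cell on which $P(t)$ is a local norm at all $v \in S$. For $x^{(j)}$ as above, $P(t)$ is a local norm everywhere. By (c), the failures of the Hasse principle have upper density at most $\varepsilon$. \qed

\begin{example}
Property (c) holds when $100\%$ of the Galois closures have group $S_m$, by a theorem of Kunyavski\u\i{} and Voskresenski\u\i{} (see \cite{V}). Proposition \ref{symmetric} applies to the following families.

(1) The extensions of $k$ of degree $m = 3$, $4$ or $5$ with group $S_m$, ordered by discriminant. By \cite{BSW}, Theorem 2, local conditions that allow all algebras of squarefree discriminant at almost all places hold with density equal to the product of their local probabilities. Here an algebra $E$ has probability proportional to $1/(|{\rm Aut}(E)| \, N{\rm disc}(E))$. This gives (a) and (b).

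(2) For $k = \rat$ and any $m \ge 3$, the fields defined by the monic irreducible polynomials of degree $m$ in $\ent[T]$, ordered by height. Property (a) follows from the Chinese remainder theorem, and (c) from Hilbert's irreducibility theorem. If there is no unramified factor at $p$, then the polynomial has no simple root modulo $p$. This condition has codimension at least $2$, so (b) follows from Ekedahl's sieve \cite{E}.
\end{example}

\section{An application to conic bundles}\label{conic section}

Let $f_1,f_2,f_3 \in k[t]$ be non-constant polynomials with separable product. For $a,b \in k^\times/k^{\times 2}$, let $X_{a,b}$ be a smooth projective model of the surface
$$a f_1(t) z_1^2 + b f_2(t) z_2^2 = f_3(t) z_3^2$$
in ${\bf A}^1 \times {\bf P}^2$. The conductor of $a$ is that of $k(\sqrt a)/k$. There are $\asymp D$ classes of conductor at most $D$.

\begin{theo}\label{conics}
There is $\delta > 0$ such that $X_{a,b}$ fails the Hasse principle for only $O(D^{2-\delta})$ pairs $(a,b)$ of classes of conductor at most $D$.
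\end{theo}

\noindent
{\bf Proof.} Homogenize the $f_j$. If the parity of one degree differs from that of the other two, multiply the corresponding form by the linear form vanishing at infinity. After a linear change of variables, we may thus assume that the $f_j$ are non-constant polynomials with separable product, whose degrees have the same parity.

The generic fibre is the conic of the quaternion algebra $\alpha = (af_1f_3, bf_2f_3)$, which is unramified at infinity. Set $\gamma = \alpha(\infty) \in {\rm Br}(k)$, and let $\gamma_v \in \ent/2\ent$ be its local invariants.

Let the $P_i$ be the monic irreducible factors of $f_1f_2f_3$. Take $A = (\ent/2\ent)^2$ and $A_i = \ent/2\ent$, and let $\chi$ be the pair of characters defined by $a$ and $b$. According as $P_i$ divides $f_1$, $f_2$ or $f_3$, the residue of $\alpha$ at $P_i$ is the square class of
$$b \, (f_2f_3)(\theta_i), \qquad a \, (f_1f_3)(\theta_i), \qquad -ab \, (f_1f_2)(\theta_i).$$
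This residue is of the form $\xi_i$ of Notation \ref{data}, where $a_i$ does not depend on $(a,b)$, and $\varphi_i$ is respectively the second projection, the first projection, or their sum. We choose $S$ such that the leading coefficients of the $f_j$ are in $\cO_S^\times$. Then $\gamma_v = 0$ for $v \notin S \cup R$.

By Faddeev's exact sequence (\cite{GS}, \S 6.4), we have $\sum_i {\rm cor}_{k_i/k}(\xi_i) = 0$ and $\alpha = \gamma + \sum_i {\rm cor}_{k_i/k}(\xi_i, t - \theta_i)$. Hence, if $x \in k_v^2$ and $F(x) \neq 0$, the fibre over $(x_0:x_1)$ has a $k_v$-point if and only if
\begin{equation}\label{fibre}
\gamma_v + \sum_i \beta_{i,v}(x) = 0.
\end{equation}

We have $N(\chi) \le D^2$. Take $Y = D^{1/2}$. If $\chi$ is not $Y$-large, then one of the classes $a$, $b$, $ab$ lies in a set of cardinality $O(Y)$; this excludes $O(D^{3/2})$ pairs. Excluding $O(D^{2-\delta})$ more pairs, we may assume that the conclusion of Theorem \ref{main} holds for $\chi$.

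Suppose that $X_{a,b}$ is everywhere locally soluble. As local points are Zariski dense, there is a cell $U$ on which (\ref{fibre}) holds for all $v \in S$. We look for $b_{i,\fq} \in \varphi_i(I_\fq)$ such that
\begin{equation}\label{system}
\sum_{\fq \in R} b_{i,\fq} = \beta_i(U) \quad \text{for all } i, \qquad \sum_i b_{i,\fq} = \gamma_\fq \quad \text{for all } \fq \in R.
\end{equation}
Consider the bipartite graph whose vertices are the indices $i$ and the primes $\fq \in R$, with an edge between $i$ and $\fq$ if $\varphi_i(I_\fq) \neq 0$. The group $I_\fq$ has order $2$, so $\fq$ is joined to all the factors of two of the three polynomials $f_j$. As the $f_j$ are non-constant, any two primes have a common neighbour. Every index has a neighbour, since $\chi$ is $Y$-large. Hence the graph is connected.

The system (\ref{system}) asks for a $\ent/2\ent$-valued function on the edges with a given sum at each vertex. On a connected graph, such a function exists if the given sums add up to $0$. Here their total is $\sum_{v \in S \cup R} \gamma_v = 0$, so (\ref{system}) has a solution.

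Theorem \ref{main} now gives $x \in k^2 \cap U$ such that (\ref{fibre}) holds for all $v$. By the Hasse--Minkowski theorem, the fibre over $(x_0:x_1)$ has a rational point. This point is smooth, so $X_{a,b}(k) \neq \varnothing$ by the Lang--Nishimura lemma. \qed

\end{document}
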